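\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title[Superlinear growth of the $u$-invariant]{Superlinear growth of the $u$-invariant under finite extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\begin{abstract}
We prove that there is no constant $C$ such that $u(L)\leq C\,u(F)$ for all finite field extensions $L/F$, and that the ratio $u(F(t))/u(F)$ is unbounded as well. The proof rests on a sequence of numerical invariants of quadratic forms, defined by means of algebraic cobordism, each of which satisfies an analogue of the index reduction theorem.
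\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a field of characteristic different from $2$ and $u(F)$ its $u$-invariant, the supremum of the dimensions of anisotropic quadratic forms over $F$. This article settles, in the negative, the problem of whether $u(L)\leq C\,u(F)$ holds for all finite extensions $L/F$ with an absolute constant $C$. For any integers $n\geq 0$ and $a\geq 1$, we construct a field $F$ of characteristic $0$ and a multiquadratic extension $L/F$ of degree $2^n$ with
\[u(F)=2^{n+2}a\qquad\text{and}\qquad u(L)\geq \Big(1+\frac{n}{2}\cdot\frac{a-1}{a}\Big)\,u(F)\]
(Theorem \ref{main}). For instance, one can have $u(F)=128$ and $u(L)\geq 272$ in degree $8$. It follows that the ratio $u(L)/u(F)$ is also unbounded on extensions of odd degree (Corollary \ref{degrees}) and that $u(F(t))/u(F)$ is unbounded (Corollary \ref{function}).

The general upper bound is due to D.\,B.\,Leep \cite{Leep}: one has $u(L)\leq \frac{N+1}{2}\,u(F)$ if $[L:F]=N$. Applied along a tower of $n$ quadratic extensions, it gives the factor $(3/2)^n$. For the fields usually met in arithmetic and geometry, the $u$-invariant is expected to be preserved by finite extensions and to double in transcendence degree one (see the introduction of \cite{HHK}). This fails for general fields. A.\,S.\,Merkurjev \cite{Mer} realized all even $u$-invariants by towers of function fields of quadrics, and Leep and Merkurjev \cite{LeMe} used his method to show that the $u$-invariant can increase in a finite extension. Their paper is the closest to ours. We know of no earlier example with $u(L)>2u(F)$. Towers of the same kind produced the odd $u$-invariants of O.\,T.\,Izhboldin \cite{Izh}, A.\,Vishik \cite{Vis} and N.\,A.\,Karpenko \cite{Kar}.

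It is also a long-standing question whether $u(F(t))$ admits any bound at all in terms of $u(F)$ (see the introductions of \cite{BDM} and \cite{Pum}). We do not decide this question. Our examples show that such a bound, if it exists, cannot be smaller than $\frac12 u\log_2u$ when $u=u(F)\geq 8$ is a power of $2$.

In Merkurjev's construction, anisotropy is certified by the Schur index of a Clifford algebra. This index is not suited to Laurent series fields, since the Clifford algebra of $\varphi\perp t\varphi$ has index at most $2$ however large $\varphi$ is. We replace it by integers $\delta_r(\varphi)\leq \dim\varphi$, $r\geq 0$, read off from the algebraic cobordism ring of the complement of the projective quadric of $\varphi$. The equality $\delta_r(\varphi)=\dim\varphi$ forces $\varphi$ to be anisotropic, and two properties make these integers useful. First, one has $\delta_{r+1}(\varphi\perp t\varphi)\geq 2\delta_r(\varphi)$. Second, $\delta_r(\psi)$ does not drop over the function field of a form $q$, provided that some field extension raises the Witt index of $q$ sufficiently more than it lowers $\delta_r(\psi)$. Now the passage from $L/F$ to $L((\sqrt t))/F((t))$ doubles both $u$-invariants, while the forms over $F((t))$ have anisotropic dimension at most $u(F)$ over $L((\sqrt t))$. By the second property, this slack can be converted into an increase of almost $1/2$ in the ratio. By the first, the operation can be repeated.

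Several of the tools have a history. Generalized cohomology of complements of split quadrics was used by D.\,Dugger and D.\,C.\,Isaksen \cite{DI} to study sums-of-squares formulas. The ideals $I_r$ below appear in the computation of the cobordism of Pfister quadrics by Vishik and N.\,Yagita \cite{VY}. Our treatment of involutions follows the fixed point method of T.\,tom Dieck \cite{tD}.

The text proceeds from algebra to geometry and then to the construction. Section 2 contains three lemmas on formal group laws. In section 3, we define the invariants $\delta_r$. Their behavior over Laurent series fields is studied in section 4 (Theorem \ref{laurent}), and their behavior over function fields of quadrics in section 5 (Theorem \ref{reduction}). Section 6 provides the inductive step, from which the results on the $u$-invariant are derived in section 7.

\section{The $2$-series}

Let $\LL$ be the Lazard ring. We write $+_\Omega$ and $-_\Omega$ for the sum and the difference with respect to the universal formal group law, and we set
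\[[2](h):=h+_\Omega h=h\cdot\tau(h)\in\LL[[h]].\]
For $r\geq 0$, let $v_r$ be the coefficient of $h^{2^r}$ in $[2](h)$, so that $v_0=2$. Put $I_r:=(v_0,\dots,v_{r-1})$ and $\LL_r:=\LL/I_r$, with $I_0=0$.

Two classical facts are needed (see \cite[Appendix A2]{Rav}). First, $\LL$ is a polynomial ring over $\mathbb{Z}$ and $v_1,v_2,\dots$ belong to a system of polynomial generators of $\LL/2$. Thus $\LL_r$ is a domain in which $v_r\neq 0$. Second, over $\LL_r$ the series $[2](h)$ involves only powers of $h^{e}$, where throughout this section
\[e:=2^r.\]
Hence we can write $[2](h)=h^e\,G_r(h^e)$ in $\LL_r[[h]]$, with
\[G_r(T)=v_r+v_{r+1}T+\cdots\in\LL_r[[T]].\]
Comparing two consecutive values of $r$ gives
\begin{equation}\label{shift}
G_r(T)=T\cdot G_{r+1}(T^2)\quad\text{in }\LL_{r+1}[[T]].
\end{equation}
We define
\[B_r:=\LL_r[[h]]/\big(G_r(h^e)\big)\qquad\text{and}\qquad \fa_r(m):=\ker\big(\LL[[h]]\to B_r/h^mB_r\big)\]
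for $m\geq 0$. The ideal $\fa_r(m)$ contains $[2](h)$ and $h^m$.

\begin{lemma}\label{regular}
One has $h^m\notin\fa_r(m+1)$, and multiplication by any element of $\LL\setminus I_{r+1}$ is injective on $B_r/h^mB_r$.
\end{lemma}

\begin{proof}
If $hf=G_r(h^e)g$ in $\LL_r[[h]]$, then $v_rg(0)=0$, so $h$ divides $g$ and $G_r(h^e)$ divides $f$. Therefore $h$ is not a zero divisor in $B_r$. Every quotient $h^jB_r/h^{j+1}B_r$ is then isomorphic to $B_r/hB_r=\LL_{r+1}$, which is a domain. Both assertions follow.
\end{proof}

The next lemma is the algebraic part of Theorem \ref{reduction}. The map $\theta$ in it is not assumed to commute with multiplication by $h$.

\begin{lemma}\label{socle}
Let $k\geq 0$, $w=(k+1)e$ and $0\leq m'\leq m\leq m'+ke$. Let
\[\theta:\LL[[h]]\to h^{m'}B_r/h^mB_r\]
be an $\LL$-linear map vanishing on the ideal $(\tau(h),h^w)$. Then $\theta(h^{w-1})=0$.
\end{lemma}

\begin{proof}
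The ideal $I_r$ is finitely generated and kills the target, so $\theta$ factors through
\[C:=\LL_r[[h]]/\big(h^{e-1}G_r(h^e),\,h^w\big).\]
Write $G_r(T)=v_r+T\,U(T)$, where $U(0)=v_{r+1}$. In $C$, one has $v_rh^{e-1}=-h^eU(h^e)\cdot h^{e-1}$, whence
\[v_r^k\,h^{e-1}=(-1)^kU(h^e)^k\,h^{w-1}=(-1)^kv_{r+1}^k\,h^{w-1}.\]
In $B_r$, the element $v_r$ is divisible by $h^e$, so $v_r^k$ kills the target of $\theta$. Thus $v_{r+1}^k\,\theta(h^{w-1})=0$, and Lemma \ref{regular} applies.
\end{proof}

The last lemma is the algebraic part of Theorem \ref{laurent}. The ring $D$ in its proof is a variant of the ring of level structures for $(\mathbb{Z}/2)^2$, which is familiar from \cite{HKR}.

\begin{lemma}\label{twovar}
Let $a,b\geq 0$, $N\geq a+b$, and put $x:=z-_\Omega y\in\LL[[y,z]]$. Suppose that $R\in\LL[[y,z]]$ lies in each of the two ideals
\[\big([2](x),\,x^N,\,f(y):f\in\fa_r(a)\big)\quad\text{and}\quad\big([2](x),\,x^N,\,f(z):f\in\fa_r(b)\big).\]
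Then $R(h,h)\in\fa_{r+1}(a+b)$.
\end{lemma}

\begin{proof}
The series $\Delta(S,T):=\big(G_r(S)-G_r(T)\big)/(S-T)$ has constant term $v_{r+1}$. Set
\[D:=\LL_r[[y,z]]/\big(G_r(y^e),\,\Delta(y^e,z^e)\big),\]
and filter $\LL_r[[y,z]]$ and its quotients by the powers of $\fm=(y,z)$. If $A$ is one of these rings, $\gr A$ is a domain and $g\in A\setminus\fm$, then $gA\cap\fm^j=g\fm^j$ for all $j$. So $\gr(A/gA)$ is the quotient of $\gr A$ by the class of $g$ in $A/\fm$. Using this twice, we find
\[\gr D=\LL_{r+2}[y,z].\]

In $D$, one has $G_r(y^e)=G_r(z^e)=0$. Hence the substitutions $h\mapsto y$ and $h\mapsto z$ both induce homomorphisms $B_r\to D$. Moreover $[2](y)=[2](z)=0$ in $D$, and consequently $[2](x)=[2](z)-_\Omega[2](y)=0$. As $x\in\fm$, the image $\bar R$ of $R$ in $D$ satisfies
\[\bar R\in (y^aD+\fm^N)\cap(z^bD+\fm^N).\]
Suppose that $\bar R\in\fm^j\setminus\fm^{j+1}$ for some $j<a+b$. Since $j<N$, the initial form of $\bar R$ is divisible by $y^a$ and by $z^b$ in the polynomial ring $\gr D$. This is impossible in degree $j$. Therefore $\bar R\in\fm^{a+b}$.

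Finally, consider the substitution $y,z\mapsto h$ with values in $\LL_{r+1}[[h]]$. By \eqref{shift}, it sends $G_r(y^e)$ to $h^eG_{r+1}(h^{2e})$. It sends $\Delta(y^e,z^e)$ to the derivative $G_r'(h^e)$, which equals $G_{r+1}(h^{2e})$ by \eqref{shift}, because $2=0$ in $\LL_{r+1}$. We thus get a homomorphism $D\to B_{r+1}$ which maps $\fm$ into $hB_{r+1}$ and $\bar R$ to the class of $R(h,h)$. That class is then divisible by $h^{a+b}$.
\end{proof}

\section{The invariants $\delta_r$}

From now on, fields have characteristic $0$, varieties are quasi-projective and quadratic forms are non-degenerate. The Witt index is denoted by $i_0$ and the hyperbolic plane by $\HH$.

\subsection{Algebraic cobordism}

Let $\Omega$ be the algebraic cobordism of M.\,Levine and F.\,Morel \cite{LM}. The group $\Omega(Y)$ is generated by the classes $[Z\to Y]$ of projective morphisms with $Z$ smooth. For every field $E$, one has $\Omega(\Spec E)=\LL$, compatibly with field extensions. We use freely homotopy invariance, the projective bundle theorem, the projection formula, base change in transverse squares and the localization sequence
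\[\Omega(Y')\to\Omega(Y)\to\Omega(Y\setminus Y')\to 0\]
for $Y'$ closed in $Y$. In particular $\Omega(\PP^{d-1})=\LL[[h]]/(h^d)$ over any field, with $h=c_1(\OO(1))$. We record two consequences of this theory.

\begin{enumerate}[(A)]
\item If $Y\to T$ is a morphism of smooth varieties with $T$ connected, the restriction from $\Omega(Y)$ to the cobordism of the generic fiber is surjective. Indeed, a generator spreads out over a dense open subset of $T$, and then extends by localization.
\item Let $T$ be a smooth connected $E$-variety and $\xi\in\Omega(T\times\PP^{d-1})$. The element of $\LL[[h]]/(h^d)$ obtained by restricting $\xi_M$ to a point of $T(M)$ depends neither on the field extension $M/E$ nor on the point. Indeed, by the generalized degree formula \cite[\S 4.4]{LM}, the $\LL$-module $\Omega(T)$ is generated by $1$ and by classes of positive codimension, and the latter vanish at every point.
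\end{enumerate}

\subsection{Definition and first properties}

Let $\varphi$ be a quadratic form on an $E$-vector space $V$ of dimension $d\geq 1$. Let $X_\varphi\subset\PP(V)$ be its projective quadric, which is empty if $d=1$, and put $Y_\varphi:=\PP(V)\setminus X_\varphi$. We denote by $\mathcal{I}(\varphi)$ the kernel of the surjection
\[\LL[[h]]\to\Omega(\PP(V))\to\Omega(Y_\varphi).\]
By localization, a series belongs to $\mathcal{I}(\varphi)$ if and only if its class in $\Omega(\PP(V))$ is pushed forward from $X_\varphi$.

\begin{defi}
For $r\geq 0$, we let $\delta_r(\varphi)$ be the largest integer $m\geq 0$ such that $\mathcal{I}(\varphi)\subset\fa_r(m)$.
\end{defi}

Since $h^d\in\mathcal{I}(\varphi)$, Lemma \ref{regular} shows that $\delta_r(\varphi)\leq d$. For any field extension $M/E$, one has $\mathcal{I}(\varphi)\subset\mathcal{I}(\varphi_M)$, so $\delta_r(\varphi_M)\leq\delta_r(\varphi)$.

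\begin{lemma}\label{basic}
\begin{enumerate}[(i)]
\item If $\delta_r(\varphi)=\dim\varphi$, then $\varphi$ is anisotropic.
\item If $M$ is the union of a directed family of extensions $M_i/E$, then $\delta_r(\varphi_M)=\min_i\delta_r(\varphi_{M_i})$.
\item The form $\langle t_1,\dots,t_d\rangle$ over the rational function field $E(t_1,\dots,t_d)$ satisfies $\delta_r=d$.
\item One has $\delta_r(\varphi\perp\HH)\geq\delta_r(\varphi)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A rational point of $X_\varphi$ gives $h^{d-1}\in\mathcal{I}(\varphi)$, and $h^{d-1}\notin\fa_r(d)$.

(ii) Every generator $[Z\to (X_\varphi)_M]$ is defined over some $M_i$.

(iii) The hypersurface $\sum t_ix_i^2=0$ in $\Af^d\times\PP^{d-1}$ is a vector bundle over $\PP^{d-1}$, so its cobordism is generated over $\LL$ by the powers of $h$. By (A), the same holds for its generic fiber over $\Af^d$, which is the quadric under consideration. The class of a quadric in $\Omega(\PP^{d-1})$ is $c_1(\OO(2))=[2](h)$. Hence $\mathcal{I}=([2](h),h^d)\subset\fa_r(d)$.

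(iv) Write $\psi=\varphi\perp\HH$ as $\varphi(v)+yz$. Let $H$ be the hyperplane $z=0$ and $C:=X_\psi\cap H$. Since $X_\psi\setminus C$ is an affine space, the $\LL$-module $\Omega(X_\psi)$ is generated by $1$ and by the image of $\Omega(C)$. The push-forward from $H$ is multiplication by $h$. So the ideal $\mathcal{I}(\psi)$ is generated by $h^{d+2}$, $[2](h)$ and the products $hf$ in which $f$ vanishes in $\Omega(H\setminus C)$. Such an $f$ lies in $\mathcal{I}(\varphi)$, because $Y_\varphi\subset H\setminus C$. Thus $\mathcal{I}(\psi)\subset([2](h))+h\,\mathcal{I}(\varphi)$.
\end{proof}

\section{Laurent series fields}

By a theorem of Springer, the form $\varphi_0\perp t\varphi_1$ is anisotropic over $k((t))$ when $\varphi_0$ and $\varphi_1$ are anisotropic over $k$. The corresponding statement for our invariants requires raising $r$ by one.

\begin{thm}\label{laurent}
Let $\varphi_0$ and $\varphi_1$ be quadratic forms of positive dimension over a field $k$, and let $\psi=\varphi_0\perp t\varphi_1$ over $k((t))$. Then
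\[\delta_{r+1}(\psi)\geq\delta_r(\varphi_0)+\delta_r(\varphi_1).\]
\end{thm}

\begin{proof}
Put $a=\delta_r(\varphi_0)$, $b=\delta_r(\varphi_1)$ and $d=\dim\psi$, so that $d\geq a+b$. Let $V_i$ be the space of $\varphi_i$, let $P:=\PP(V_0\oplus V_1)$, and let $X\subset P$ be the $k$-quadric of $\varphi_0\perp\varphi_1$. The group $\Gamma=\{\pm1\}$ acts on $P$ and on $X$, through the trivial action on $V_0$ and the sign action on $V_1$.

Let $Z$ be a smooth projective $k((t))$-variety with a morphism to $X_\psi$, and let $f\in\LL[[h]]$ represent its class in the cobordism of the ambient projective space. The ideal $\mathcal{I}(\psi)$ is generated by $h^d$ and such series $f$. We therefore have to prove that $f\in\fa_{r+1}(a+b)$.

\medskip

We first turn $Z$ into a $k$-variety with an involution. The morphism $Z\to X_\psi$ is defined over a subfield $E\subset k((t))$ which is finitely generated over $k(t)$, and we now regard it over $E$. Let $s=\sqrt t$ and $E':=E(s)\subset k((s))$, and identify $\Gamma$ with the Galois group of $E'/E$. The linear map $(x_0,x_1)\mapsto(x_0,sx_1)$ induces an isomorphism
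\[X_\psi\times_E\Spec E'\simeq X\times_k\Spec E',\]
which carries the Galois action on the left to the diagonal action on the right. We obtain an equivariant morphism $Z_{E'}\to X\times_k\Spec E'$ whose class in $\Omega(P_{E'})$ is $f$.

Resolution of singularities can be performed equivariantly and without modifying the smooth locus (see \cite[Chapter 3]{Kol}). Normalizing a projective model of $E$ in $E'$ and resolving, we get a smooth projective $\Gamma$-variety $W$ over $k$ with function field $E'$. The inclusion $E'\subset k((s))$ extends to an equivariant morphism $\Spec k[[s]]\to W$. The image of the closed point is a $\Gamma$-fixed rational point $w\in W(k)$. Next, embed $Z$ in some $\PP^j\times X_\psi$, take the closure of $Z_{E'}$ in $\PP^j\times X\times W$, where $\Gamma$ acts trivially on $\PP^j$, and resolve. This gives a smooth projective $\Gamma$-variety $\mathcal{Z}$ with an equivariant morphism $\mathcal{Z}\to X\times W$, whose generic fiber over $W$ is $Z_{E'}$. By (B),
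\begin{equation}\label{fiber}
[\mathcal{Z}\to P\times W]\big|_{P\times\{w\}}=f\quad\text{in }\Omega(P).
\end{equation}

\medskip

We now apply the algebraic Borel construction of \cite{Tot}. For a smooth $\Gamma$-variety $Y$, put $Y_\Gamma:=\big(Y\times(\Af^d\setminus 0)\big)/\Gamma$, where $\Gamma$ acts on $\Af^d$ by the sign. Let $S:=(\Af^d\setminus 0)/\Gamma$, let $\mathcal{L}$ be the line bundle on $S$ attached to the sign character, and set $x:=c_1(\mathcal{L})$. The variety $S$ is the complement of the zero section in the line bundle $\OO(2)$ over $\PP^{d-1}$, and $\mathcal{L}$ is the pull-back of $\OO(1)$. By localization, for every quadratic form $\varphi$ over $k$,
\begin{equation}\label{lens}
\Omega(Y_\varphi\times S)=\LL[[h,x]]/\big(\mathcal{I}(\varphi),\,[2](x),\,x^d\big).
\end{equation}

Let $\xi\in\Omega(P_\Gamma)$ be the restriction of $[\mathcal{Z}_\Gamma\to(P\times W)_\Gamma]$ to $(P\times\{w\})_\Gamma$. Since $\mathcal{Z}$ maps to $X\times W$, the class $\xi$ vanishes on $(P\setminus X)_\Gamma$. The variety $P_\Gamma$ is the bundle of lines in $(V_0\otimes\OO_S)\oplus(V_1\otimes\mathcal{L})$. Hence the $\LL$-algebra $\Omega(P_\Gamma)$ is generated by $x$ and $y:=c_1(\OO(1))$. Setting
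\[z:=y+_\Omega x=c_1(\OO(1)\otimes\mathcal{L}),\]
we can write $\xi=R(y,z)$ for some power series $R$ over $\LL$.

The fiber of $P_\Gamma\to S$ over the image of a rational point of $\Af^d\setminus0$ is $P$, and both $y$ and $z$ restrict to $h$ on it. As $\mathcal{Z}_\Gamma\to S$ is smooth, base change and \eqref{fiber} yield
\begin{equation}\label{diagonal}
R(h,h)\equiv f\pmod{h^d}.
\end{equation}
On the other hand, $(P\setminus X)_\Gamma$ contains $Y_{\varphi_0}\times S$ and $Y_{\varphi_1}\times S$, so $\xi$ vanishes on both. On the first, $y$ restricts to $h$. On the second, the tautological line bundle is $\OO_{\PP(V_1)}(-1)\otimes\mathcal{L}$, so that $z$ restricts to $h$. In view of \eqref{lens} and of the inclusions $\mathcal{I}(\varphi_0)\subset\fa_r(a)$ and $\mathcal{I}(\varphi_1)\subset\fa_r(b)$, the series $R$ satisfies the hypothesis of Lemma \ref{twovar} with $N=d$. Therefore $R(h,h)\in\fa_{r+1}(a+b)$, and \eqref{diagonal} gives $f\in\fa_{r+1}(a+b)$.
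\end{proof}

\begin{rem}
The class of the double cover $\Af^d\setminus0\to S$ is $\tau(x)$. In the ring $D$ of Lemma \ref{twovar}, one has $x\,\tau(x)=0$ and $x$ has the nonzero initial form $z-y$, so $\tau(x)$ lies in every power of $\fm$. The above computation thus takes place modulo norms from the double cover. For Chow rings, the technique of factoring out the norms from a quadratic extension is used in \cite{Fino}.
\end{rem}

\section{Function fields of quadrics}

This section contains our substitute for the index reduction theorem of \cite{Mer}. We begin with a relation which is known for split quadrics (see \cite[\S 4]{GLPS}), and include a short proof.

\begin{lemma}\label{linear}
Let $q$ be a quadratic form of dimension $n$ with a totally isotropic subspace $U$ of dimension $w\geq1$, where $n>2w$. Let $Q$ be its quadric, $\eta\in\Omega(Q)$ the hyperplane class and $l:=[\PP(U)\to Q]$. Then $\eta^{w-1}l$ is the class of a rational point, $\eta^wl=0$, and
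\[\tau(\eta)\cdot l=\eta^{n-w-1}.\]
\end{lemma}

\begin{proof}
The first two assertions come from the projection formula. Let $V$ be the space of $q$. Since $n>2w$, there is an anisotropic vector in $U^\perp$. Let $U'$ be the span of $U$ and this vector. As a set, $Q\cap\PP(U')=\PP(U)$. Linear projection therefore defines a morphism
\[Q\setminus\PP(U)\to\PP(V/U')=\PP^{n-w-2}\]
which pulls $\OO(1)$ back to $\OO(1)$. So $\eta^{n-w-1}$ vanishes outside $\PP(U)$, and by localization it equals $g(\eta)\,l$ for some $g\in\LL[h]$. Pushing forward to $\PP(V)$, we get $h^{n-w-1}[2](h)\equiv g(h)\,h^{n-w}$ modulo $h^n$. Thus $g\equiv\tau$ modulo $h^w$.
\end{proof}

\begin{thm}\label{reduction}
Let $r,k\geq0$ and $w=(k+1)2^r$. Let $\psi$ and $q$ be quadratic forms over a field $E$, with $\dim q>2w$. Suppose that there is a field extension $M/E$ such that
\[i_0(q_M)\geq w\qquad\text{and}\qquad\delta_r(\psi_M)\geq\delta_r(\psi)-k\,2^r.\]
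Then $\delta_r(\psi_{E(q)})=\delta_r(\psi)$, where $E(q)$ is the function field of the quadric $Q$ of $q$.
\end{thm}

\begin{proof}
Put $d=\dim\psi$, $m=\delta_r(\psi)$ and $m'=\delta_r(\psi_M)$, so that $m'\leq m\leq m'+k2^r$. Let $P$ be the projective space containing $X_\psi$, and let $f\in\mathcal{I}(\psi_{E(q)})$. We must show that $f\in\fa_r(m)$.

By (A), there is a class $\xi\in\Omega(Q\times P)$, pushed forward from $Q\times X_\psi$, whose restriction to the generic point of $Q$ is $f$. It defines an $\LL$-linear map
\[\Xi:\Omega(Q_M)\to\Omega(P_M)=\LL[[h]]/(h^d),\qquad\alpha\mapsto (p_2)_*\big(p_1^*(\alpha)\cdot\xi_M\big).\]
By the projection formula, every value of $\Xi$ is pushed forward from $(X_\psi)_M$, and so lies in $\mathcal{I}(\psi_M)/(h^d)$. For the same reason, $\Xi(\alpha)$ lies in $\mathcal{I}(\psi)/(h^d)$ whenever $\alpha$ is defined over $E$. Finally, by (B), the map $\Xi$ sends the class of any rational point of $Q_M$ to $f$.

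Let $\eta$ and $l$ be as in Lemma \ref{linear} for the form $q_M$. Since $m\leq d$, we may define
\[\theta:\LL[[h]]\to B_r/h^mB_r,\qquad g\mapsto\Xi\big(g(\eta)\,l\big).\]
This map is $\LL$-linear, and its values lie in $h^{m'}B_r/h^mB_r$ because $\mathcal{I}(\psi_M)\subset\fa_r(m')$. It vanishes on the multiples of $h^w$. It also vanishes on the multiples of $\tau(h)$, because the class $g(\eta)\tau(\eta)\,l=g(\eta)\,\eta^{\dim q-w-1}$ is defined over $E$ and $\mathcal{I}(\psi)\subset\fa_r(m)$. Lemma \ref{socle} now gives $\theta(h^{w-1})=0$. As $\eta^{w-1}l$ is the class of a rational point, this says that $f\in\fa_r(m)$.
\end{proof}

\section{Towers of fields}

We carry out Merkurjev's construction \cite{Mer} inside a given field. In this way, a single extension $M$ serves in Theorem \ref{reduction} at all stages of the tower.

\begin{lemma}\label{tower}
Let $u\geq2$, let $K$ be an uncountable field with $u(K)\leq u$, and let $F_1\subset K$ be a countable subfield. There is a chain $F_1\subset F_2\subset\cdots$ of subfields of $K$ whose union $F$ satisfies $u(F)\leq u$, and in which each $F_{i+1}$ is $F_i$-isomorphic to $F_i(q_i)$ for a form $q_i$ over $F_i$ of dimension $u+1$.
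\end{lemma}

\begin{proof}
Let $q$ be a form of dimension $u+1$ over a countable subfield $E\subset K$. It is isotropic over $K$, hence over some countable field $E'$ with $E\subset E'\subset K$. The extension $E'(q)/E'$ is purely transcendental, and $K/E'$ has infinite transcendence degree. So $E'(q)$, and with it $E(q)$, embeds in $K$ over $E$.

We may thus choose the form $q_i$ freely at each stage. Each $F_j$ is countable and carries only countably many diagonal forms. By a diagonal enumeration, we can arrange that every $(u+1)$-dimensional diagonal form over every $F_j$ is used as $q_i$ for some $i\geq j$. Then all forms of dimension $u+1$ over $F$ are isotropic.
\end{proof}

\begin{prop}\label{step}
Let $r,k\geq0$, $w=(k+1)2^r$ and $u\geq2w$. Let $K$ be an uncountable field, $K_0\subset K$ a countable subfield and $L_0/K_0$ a finite extension such that $M:=L_0\otimes_{K_0}K$ is a field. Let $\varphi$ be a quadratic form over $L_0$. Assume that
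\begin{enumerate}[(i)]
\item $u(K)\leq u$;
\item every form of dimension $u+1$ over $K$ has Witt index at least $w$ over $M$;
\item $\delta_r(\varphi_M)=\dim\varphi$.
\end{enumerate}
Then there exist a countable field $F$ with $K_0\subset F\subset K$ and $u(F)\leq u$, and a form $\psi$ over the field $L:=L_0\otimes_{K_0}F$, such that
\[\delta_r(\psi)=\dim\psi=\dim\varphi+k\,2^{r+1}.\]
\end{prop}

\begin{proof}
Let $d:=\dim\varphi+k2^{r+1}$ and choose a diagonalization
\[\varphi\perp(k2^r)\HH\simeq\langle a_1,\dots,a_d\rangle\]
over $L_0$. Pick elements $y_1,\dots,y_d\in K$ which are algebraically independent over $K_0$. Set $F_1:=K_0(y_1^2,\dots,y_d^2)$ and
\[\psi:=\langle a_1y_1^2,\dots,a_dy_d^2\rangle\quad\text{over }L_1:=L_0\otimes_{K_0}F_1.\]
The entries of $\psi$ are algebraically independent over $L_0$ and generate $L_1$, so $\delta_r(\psi)=d$ by Lemma \ref{basic}(iii). Over $M$, however, $\psi$ becomes isometric to $\varphi_M\perp(k2^r)\HH$. By assumption (iii) and Lemma \ref{basic}(iv),
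\begin{equation}\label{gap}
\delta_r(\psi_M)\geq\dim\varphi+k2^r=d-k2^r.
\end{equation}

Take the chain $(F_i)$ and its union $F$ from Lemma \ref{tower}, and put $L_i:=L_0\otimes_{K_0}F_i$. These are subfields of $M$, and $L_{i+1}\simeq L_i(q_i)$ over $L_i$. Since $q_i$ is defined over a subfield of $K$, assumption (ii) gives $i_0((q_i)_M)\geq w$. Besides, $\dim q_i=u+1>2w$. By \eqref{gap} and Theorem \ref{reduction}, the equality $\delta_r(\psi_{L_i})=d$ implies $\delta_r(\psi_{L_{i+1}})=d$. It therefore holds for all $i$, and $\delta_r(\psi_L)=d$ by Lemma \ref{basic}(ii).
\end{proof}

\section{Growth of the $u$-invariant}

Recall from \cite[Chapter VI, \S1]{Lam} that every form over $F((t))$ is isometric to $q_0\perp tq_1$ with $q_0,q_1$ defined over $F$, and that this form is anisotropic if and only if $q_0$ and $q_1$ are. In particular $u(F((t)))=2u(F)$.

\begin{thm}\label{main}
For any integers $n\geq0$ and $a\geq1$, there exist a countable field $F$ of characteristic $0$ and a multiquadratic extension $L/F$ of degree $2^n$ such that
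\[u(F)=2^{n+2}a\qquad\text{and}\qquad u(L)\geq 2^{n+1}\big(2a+n(a-1)\big).\]
In particular, there is no constant $C$ such that $u(L)\leq C\,u(F)$ for all finite field extensions $L/F$.
\end{thm}

\begin{proof}
Fix $a$, and put $u_n:=2^{n+2}a$ and $m_n:=2^{n+1}(2a+n(a-1))$. By induction on $n$, we construct $L/F$ with $u(F)=u_n$, together with a form $\psi$ over $L$ such that
\[\delta_n(\psi)=\dim\psi=m_n.\]
Such a form is anisotropic by Lemma \ref{basic}(i).

For $n=0$, we apply Proposition \ref{step} to
\[K=M=\mathbb{C}((t)),\quad K_0=L_0=\mathbb{Q}(t),\quad\varphi=\langle1,t\rangle,\]
with $r=0$, $k=2a-1$, $w=2a$ and $u=4a$. Assumptions (i) and (ii) hold because $u(K)=2$. The quadric of $\varphi_M$ is the spectrum of a field, so its cobordism is generated by $1$ over $\LL$. Hence $\mathcal{I}(\varphi_M)=([2](h),h^2)$, which gives (iii). We obtain a field $F=L$ with $u(F)\leq4a$ and a form $\psi$ with $\delta_0(\psi)=\dim\psi=4a$. Thus $u(F)=4a$.

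Suppose now that $F$, $L$ and $\psi$ have been constructed for some $n$. Let $t$ be a new variable and $s=\sqrt t$. We apply Proposition \ref{step} to
\[K=F((t)),\quad K_0=F(t),\quad L_0=L(s),\quad M=L((s)),\quad\varphi=\psi\perp s\psi,\]
with $r=n+1$, $k=a-1$, $w=2^{n+1}a=u_n/2$ and $u=2u_n$. Assumption (i) holds since $u(K)=2u_n$. A form $q_0\perp tq_1$ of dimension $2u_n+1$ over $K$ becomes isometric over $M$ to $q_0\perp q_1$. The latter form is defined over $F$, so its Witt index is at least $(u_n+1)/2>w$. This proves (ii). Assumption (iii) is Theorem \ref{laurent} for the field $L((s))$.

We get a countable field $F'$ with $F(t)\subset F'\subset F((t))$ and $u(F')\leq2u_n$. Equality holds, because for an anisotropic form $\rho$ of dimension $u_n$ over $F$, the form $\rho\perp t\rho$ is defined over $F'$ and is anisotropic over $F((t))$. The field $L':=L(s)\otimes_{F(t)}F'$ is multiquadratic of degree $2^{n+1}$ over $F'$, and it carries a form $\psi'$ with
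\[\delta_{n+1}(\psi')=\dim\psi'=2m_n+(a-1)2^{n+2}=m_{n+1}.\]
This ends the induction. For the last assertion, take $a=2$, so that $m_n/u_n=1+n/4$.
\end{proof}

Let $\gamma(N)$ be the supremum of $u(L)/u(F)$ over all field extensions $L/F$ of degree $N$ with $u(F)$ finite. Leep's theorem says that $\gamma(N)\leq(N+1)/2$.

\begin{cor}\label{degrees}
For every $N\geq1$, one has $\gamma(N)\geq1+\frac12\lfloor\log_2N\rfloor$.
\end{cor}

\begin{proof}
Let $n=\lfloor\log_2N\rfloor$, and take $L/F$ as in Theorem \ref{main}. We construct an extension $L'/F'$ of degree $N$ with $u(F')=u(F)$ and $u(L')\geq u(L)$. The result then follows by letting $a$ tend to infinity.

Write $L=F(\alpha_0)$, and choose a separable monic polynomial $p_0\in F[T]$ of degree $N$ with $p_0(\alpha_0)=0$. Since $F$ is countable, $p_0$ lifts to a monic polynomial $p\in F[[t]][T]$ whose $N$ non-leading coefficients are algebraically independent over $F$. Let $F_1$ be the field they generate over $F$. The polynomial $p$ is irreducible over $F_1$. Every form over the Puiseux series field $K=\bigcup_jF((t^{1/j}))$ is extended from $F$, and anisotropic forms over $F$ stay anisotropic over $K$. So $u(K)=u(F)$, and Lemma \ref{tower} provides a field $F'$ with $F_1\subset F'\subset K$ and $u(F')=u(F)$. The quadrics of the tower are geometrically integral. Hence $F_1$ is algebraically closed in $F'$, and $p$ remains irreducible over $F'$.

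By Hensel's lemma, $p$ has a root $\alpha\in L[[t]]$ lifting $\alpha_0$. The subfield $L':=F'(\alpha)$ of $\bigcup_jL((t^{1/j}))$ has degree $N$ over $F'$, and its $t$-adic valuation has residue field $L$. Anisotropic forms over $L$ lift to anisotropic forms over $L'$, so $u(L')\geq u(L)$.
\end{proof}

\begin{cor}\label{function}
For every power of two $u\geq8$, there is a field $F$ with $u(F)=u$ and
\[u(F(t))\geq\tfrac12\,u\,(1+\log_2u).\]
\end{cor}

\begin{proof}
Take $a=2$ and $n=\log_2u-3$ in Theorem \ref{main}. The field $F(t)$ has a discrete valuation with residue field $L$. Hence $u(F(t))\geq2u(L)\geq(2+n/2)\,u$.
\end{proof}

Leep \cite{Leep} also proved that $N$ quadratic forms over $F$ in more than $\frac{N(N+1)}2u(F)$ variables have a nontrivial common zero. No bound of the form $C\cdot N\cdot u(F)$ can replace this one.

\begin{cor}
For every $N\geq1$ and $\varepsilon>0$, there exist a field $F$ with $u(F)$ finite and a system of $N$ (possibly degenerate) quadratic forms over $F$ in at least
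\[\big(1+\tfrac12\lfloor\log_2N\rfloor-\varepsilon\big)\,N\,u(F)\]
variables without a nontrivial common zero.
\end{cor}

\begin{proof}
If $[L:F]=N$, the coordinates of an anisotropic form of dimension $m$ over $L$, taken in an $F$-basis of $L$, are $N$ quadratic forms over $F$ in $Nm$ variables with no nontrivial common zero. Now use Corollary \ref{degrees}.
\end{proof}

\begin{rem}
The field $F$ in Theorem \ref{main} can be chosen without proper extensions of odd degree. First, $\delta_r$ is unchanged by a finite extension $E'/E$ of odd degree: the push-forward gives $[E':E]\cdot\mathcal{I}(\psi_{E'})\subset\mathcal{I}(\psi)$, and Lemma \ref{regular} applies. Next, in the proof of the theorem, replace each Laurent series field $k((t))$ by $\bigcup_{j\text{ odd}}k((t^{1/j}))$. The assumptions of Proposition \ref{step} still hold, the third one by Lemma \ref{basic}(ii). By induction, $K$ now has no proper extension of odd degree, so every polynomial of odd degree over $F_i$ has a root in $K$. It remains to insert the adjunction of these roots among the steps of the tower.
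\end{rem}

\begin{thebibliography}{99}

\bibitem{BDM} {\sc Becher, K.~J., Daans, N., and Mehmeti, V.} The $u$-invariant of function fields in one variable. arXiv:2502.13086.

\bibitem{tD} {\sc tom Dieck, T.} Bordism of $G$-manifolds and integrality theorems. {\em Topology 9} (1970), 345--358.

\bibitem{DI} {\sc Dugger, D., and Isaksen, D.~C.} \'Etale homotopy and sums-of-squares formulas. {\em Math. Proc. Cambridge Philos. Soc. 145} (2008), 1--25.

\bibitem{Fino} {\sc Fino, R.} $J$-invariant of hermitian forms over quadratic extensions. {\em Pacific J. Math. 300} (2019), 375--404.

\bibitem{GLPS} {\sc Geldhauser, N., Lavrenov, A., Petrov, V., and Sechin, P.} Morava $K$-theory of orthogonal groups and motives of projective quadrics. arXiv:2011.14720.

\bibitem{HHK} {\sc Harbater, D., Hartmann, J., and Krashen, D.} Applications of patching to quadratic forms and central simple algebras. {\em Invent. Math. 178} (2009), 231--263.

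\bibitem{HKR} {\sc Hopkins, M.~J., Kuhn, N.~J., and Ravenel, D.~C.} Generalized group characters and complex oriented cohomology theories. {\em J. Amer. Math. Soc. 13} (2000), 553--594.

\bibitem{Izh} {\sc Izhboldin, O.~T.} Fields of $u$-invariant $9$. {\em Ann. of Math. (2) 154} (2001), 529--587.

\bibitem{Kar} {\sc Karpenko, N.~A.} Fields of any $u$-invariant but a $2$-power minus $1$ or $3$. Preprint, available on the author's web page.

\bibitem{Kol} {\sc Koll\'ar, J.} {\em Lectures on resolution of singularities}. Ann. of Math. Studies 166, Princeton University Press, 2007.

\bibitem{Lam} {\sc Lam, T.~Y.} {\em Introduction to quadratic forms over fields}. Grad. Stud. Math. 67, Amer. Math. Soc., 2005.

\bibitem{Leep} {\sc Leep, D.~B.} Systems of quadratic forms. {\em J. Reine Angew. Math. 350} (1984), 109--116.

\bibitem{LeMe} {\sc Leep, D.~B., and Merkurjev, A.~S.} Growth of the $u$-invariant under algebraic extensions. In {\em Recent advances in real algebraic geometry and quadratic forms}, Contemp. Math. 155, Amer. Math. Soc., 1994, 327--332.

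\bibitem{LM} {\sc Levine, M., and Morel, F.} {\em Algebraic cobordism}. Springer Monographs in Mathematics, Springer, 2007.

\bibitem{Mer} {\sc Merkurjev, A.~S.} Simple algebras and quadratic forms. {\em Izv. Akad. Nauk SSSR Ser. Mat. 55} (1991), 218--224.

\bibitem{Pum} {\sc Pumpl\"un, S.} $u$-invariants for forms of higher degree. arXiv:0705.3084.

\bibitem{Rav} {\sc Ravenel, D.~C.} {\em Complex cobordism and stable homotopy groups of spheres}, second ed. AMS Chelsea Publishing, 2004.

\bibitem{Tot} {\sc Totaro, B.} The Chow ring of a classifying space. In {\em Algebraic $K$-theory}, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999, 249--281.

\bibitem{Vis} {\sc Vishik, A.} Fields of $u$-invariant $2^r+1$. In {\em Algebra, arithmetic, and geometry, Vol. II}, Progr. Math. 270, Birkh\"auser, 2009, 661--685.

\bibitem{VY} {\sc Vishik, A., and Yagita, N.} Algebraic cobordisms of a Pfister quadric. {\em J. London Math. Soc. (2) 76} (2007), 586--604.

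\end{thebibliography}

\end{document}
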